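# Quasiconformal compression of measures and the threshold in Gehring's inverse absolute continuity problem

Claude

*Autonomous unpublished manuscript*

**Abstract.** Every measure on $\mathbb R^N$ of dimension less than $N$ can be compressed to arbitrarily small dimension by a quasiconformal homeomorphism of $\mathbb R^N$. We prove this with a dependence on the dilatation that is sharp up to logarithms. In particular, Gehring's and Väisälä's inverse absolute continuity problems have negative answers in every dimension. We also prove that, for $n\ge2$, a map of $\mathbb R^n$ with sufficiently small distortion, into any metric space, cannot send a set of positive measure to a set of zero Hausdorff $n$-measure. Gehring's problem therefore has a positive answer for small dilatation. This answers a question of Ntalampekos and Romney.

## 1. Introduction

A homeomorphism $f\in W^{1,N}_{\rm loc}(\mathbb R^N,\mathbb R^N)$ is *$K$-quasiconformal* if $\|Df\|^N\le K\det Df$ almost everywhere. The dimension of a Radon measure is
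$$\dim\mu=\inf\{\dim_H E:\ \mu(\mathbb R^N\setminus E)=0\}.$$

Let $n\ge 2$. Gehring asked whether a quasiconformal map of $\mathbb R^{n+1}$ must send each subset of a hypersurface with positive $\mathcal H^n$-measure to a set of positive $\mathcal H^n$-measure; see [NR] for the history. Väisälä [V2, 5.10] asked the same for quasisymmetric embeddings $\mathbb R^n\to\mathbb R^N$. Heinonen and Semmes [HS, Questions 15 and 16] asked it for metric targets.

### Previous results

- Quasisymmetric maps of the line can be singular, even with arbitrarily small distortion [BA]. Tukia [T] showed that they can compress Lebesgue measure to arbitrarily small dimension.
- Romney [Ro] obtained the same compression for $[0,1]^n$, with an abstract metric space as target. This answered the questions of Heinonen and Semmes.
- Qiu and Wang [QW] extended this to all finite-dimensional measures, answering a question of Bate and Orponen [BO]. Their targets are also abstract metric spaces.
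- Ntalampekos and Romney [NR] answered the questions of Gehring and Väisälä negatively for $n=2$. They left open the case $n\ge3$, and whether the image can have dimension less than one. They also asked whether inverse absolute continuity holds when $K$ is close to $1$ [NR, Question 1].

### New results

**Theorem A.** *Let $N\ge2$ and let $\mu$ be a Radon measure on $\mathbb R^N$.*

*(a) If $\dim\mu\le s<N$, then for every $K\ge2$ there is a $K$-quasiconformal map $f:\mathbb R^N\to\mathbb R^N$ with*
$$\dim f_*\mu\le C(N,s)\,\frac{(\log K)^2}{K^{1/(N-1)}}\,\dim\mu .$$

*(b) If $\mu$ is singular, there is a $K(N)$-quasiconformal map of $\mathbb R^N$ that has derivative zero $\mu$-almost everywhere.*

*(c) If $\mu$ is finite, the maps in (a) and (b) can be taken Lipschitz, after discarding a set of arbitrarily small $\mu$-measure.*

The inverse of a $K$-quasiconformal map is locally Hölder with exponent $K^{-1/(N-1)}$ [Ri]. So $\dim f_*\mu\ge K^{-1/(N-1)}\dim\mu$ always holds, and (a) is sharp up to the factor $C(\log K)^2$. Thus a lower bound exists for each fixed $K$ (compare [HK] and the discussion in [NR]), but none is uniform in $K$.

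Quasiconformal maps preserve the class of sets of dimension less than $N$ [GV]. Hence Theorem A gives a complete dichotomy:
$$\inf_{f\text{ quasiconformal}}\dim f_*\mu=\begin{cases}0,&\dim\mu<N,\\ N,&\dim\mu=N.\end{cases}$$
Part (b) characterizes singular measures, since $\det Df>0$ Lebesgue-almost everywhere.

The second theorem goes in the opposite direction. Call $f:\mathbb R^n\to(X,d)$ an *$\varepsilon$-almost similarity* if for every ball $B$, of radius $r$, there is $\lambda(B)>0$ such that
$$\big|\,d(f(y),f(z))-\lambda(B)|y-z|\,\big|\le\varepsilon\lambda(B)r\qquad(y,z\in B).\tag{1}$$
This expresses that $f$ has small quasisymmetric distortion. The factors $\lambda(B)$ need not be bounded above or below.

**Theorem B.** *For each $n\ge2$ there is $\varepsilon(n)>0$ such that every $\varepsilon(n)$-almost similarity $f$ from $\mathbb R^n$ into any metric space satisfies*
$$\liminf_{y\to x}\frac{d(f(x),f(y))}{|x-y|}>0\quad\text{for almost every }x.$$
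*In particular, $\mathcal H^n(f(E))>0$ whenever $|E|>0$.*

This is false for $n=1$ by [BA], and false for large distortion by [Ro]. Together, the two theorems show that Gehring's problem has a nontrivial threshold in every dimension and codimension.

**Corollary C.** *Let $2\le n<N$.*

*(a) There is $K_0(n,N)>1$ such that $\mathcal H^n(f(E))>0$ for every $K_0$-quasiconformal map $f$ of $\mathbb R^N$ and every $n$-rectifiable set $E$ with $\mathcal H^n(E)>0$.*

*(b) For every $\alpha>0$, some quasiconformal map of $\mathbb R^N$ sends a full-measure subset of $\mathbb R^n\times\{0\}$ to a set of dimension at most $\alpha$. For every $\delta>0$, some Lipschitz quasiconformal map does this for a subset of $[0,1]^n\times\{0\}$ of measure greater than $1-\delta$.*

We do not determine the value of the threshold.

### Methods and credit

For Theorem A we repeatedly contract most of a cube and apply a law of large numbers, as in [Ro, NR]. The stopping argument for (c) also comes from those papers. The difficulty is to undo the resulting dilatation near an arbitrary singular measure, using few scales. We do this with two moves. One is a rank-one oscillation, as in convex integration. The other uses a convex potential, built from an Alexandrov-type estimate and a Lasry–Lions-type envelope. It plays the role of the width functions of Alberti, Csörnyei and Preiss.

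For Theorem B we show that the gain from the triangle inequality dominates the fluctuations of $\lambda(B)$. The main step is a quantitative version of Hamel's classical equation for metrics whose geodesics are straight lines.

Sections 2 and 3 prove Theorem A. Section 4 proves Theorem B and is independent of them, also in its notation.

## 2. Two lemmas

**Lemma 1.** *Let $U\subset B(0,1)\subset\mathbb R^N$ be open and nonempty. There is $\varphi\in C^{1,1}(\mathbb R^N)$ with*
$$0\le D^2\varphi\le I\ \text{ a.e.},\qquad \Delta\varphi\ge1\ \text{ a.e. in }U,\qquad |\nabla\varphi|\le C(N)|U|^{1/N}\ \text{ in }B(0,1).$$

*Proof.* By exhaustion and the Arzelà–Ascoli theorem, we may assume that $U$ is a finite union of open cubes. Then $|\overline U|=|U|$. Put $q(x)=|x|^2/2$ and define $r$ by $|B(0,r)|=2|U|$. If $r\ge1/2$, take $\varphi=q$.

Otherwise, let $\mathcal C$ be the class of convex functions $w\le rq$ on $\mathbb R^N$ such that $w-q/N$ is subharmonic in $U$. The function equal to $q$ in $B(0,1)$ and to $|x|-1/2$ outside belongs to $\mathcal C$ after subtracting a constant. Hence $\varphi=\sup\mathcal C$ is a finite convex function, it belongs to $\mathcal C$, and $\varphi(x)\ge|x|-\text{const}$.

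*Regularity.* Let $g$ be the convex envelope of $q-\varphi$, and put $\varphi^*=q-g$. Since $q-\varphi\ge(1-r)q$, we have $\varphi\le\varphi^*\le rq$. Also
$$\varphi^*(x)=\sup\Big\{\sum t_i\big(\varphi(x+y_i)-q(y_i)\big):\ t_i\ge0,\ \sum t_i=1,\ \sum t_iy_i=0\Big\},$$
so $\varphi^*$ is convex. As $q-\varphi^*$ is convex too, $\varphi^*\in C^{1,1}$ and $0\le D^2\varphi^*\le I$.

The supremum is attained, because $q-\varphi$ grows superlinearly. So if $\varphi^*(x)>\varphi(x)$, then $g$ is affine on an open segment through $x$. At almost every such $x$, the matrix $D^2\varphi^*$ therefore has an eigenvalue $1$.

At almost every point of $U\cap\{\varphi^*=\varphi\}$, the matrix $D^2\varphi^*$ dominates the Alexandrov Hessian of $\varphi$, whose trace is at least $1$. Thus $\Delta\varphi^*\ge1$ a.e. in $U$. So $\varphi^*\in\mathcal C$, and $\varphi=\varphi^*$.

*Smallness.* The map $\nabla\varphi$ is $1$-Lipschitz, so $|\nabla\varphi(\overline U)|\le|U|$. Choose $z\in B(0,r)\setminus\nabla\varphi(\overline U)$. The supporting affine function $l$ of $\varphi$ with slope $z$ touches $\varphi$ on a nonempty compact set $Z$ disjoint from $\overline U$.

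If $\varphi<rq$ on $Z$, then $\max(\varphi,l+t)\in\mathcal C$ for small $t>0$, contradicting maximality. So $l$ touches $rq$ from below, which forces $l(x)=z\cdot x-|z|^2/(2r)$. From $l\le\varphi\le rq$ we get $|\varphi|\le Cr$ on $B(0,2)$. Convexity gives the gradient bound. ∎

We next choose a suitable measure of dilatation. Let $R$ be large, depending only on $N$. For $\det A>0$ put
$$\psi_k(A)=R^{-k(N-k)}\left(\frac{|\wedge^kA|}{(\det A)^{k/N}}\right)^{1/2},\qquad \Psi(A)=\sum_{k=1}^{N-1}\psi_k(A).$$
Here $|\wedge^kA|^2$ is the sum of the squares of the $k\times k$ minors, and $\psi_0=\psi_N=1$. The function $\Psi$ is scale invariant and depends only on the singular values. We take $R$ so large that $\Psi(I)<1$. The term $\psi_1$ gives
$$\|A\|\,\|A^{-1}\|\le\|A\|^N/\det A\le C\,\Psi(A)^{2N}.\tag{2}$$

**Lemma 2.** *For $R=R(N)$ large there is $c=c(N)>0$ with the following property. If $\Psi(A)\ge1$, there is a matrix $M$ with $\|M\|\le\|A\|/2$ such that one of the following holds.*

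*(P) $\Psi(A+MP)\le(1-c\operatorname{tr}P)\Psi(A)$ for every symmetric $P$ with $0\le P\le I$.*

*(L) $M$ has rank one, and $\Psi(A+tM)\le(1-ct^2)\Psi(A)$ for $|t|\le1$.*

*All the perturbed matrices have positive determinant.*

*Proof.* Constants in this proof do not depend on $R$. We may assume $A=\operatorname{diag}(\sigma_1,\dots,\sigma_N)$ with $\sigma_1\ge\dots\ge\sigma_N>0$. Put $w_j=\psi_j(A)/\Psi(A)$ for $1\le j<N$. We have $|\wedge^jA|\asymp\sigma_1\cdots\sigma_j$, and $\psi_j\le\Psi$ for $0\le j\le N$. Therefore
$$w_j^2\le\frac{\psi_j^2}{\psi_{j-1}\psi_{j+1}}\le CR^{-2}\Big(\frac{\sigma_j}{\sigma_{j+1}}\Big)^{1/2},\qquad\text{and so}\qquad w_j\frac{\sigma_{j+1}}{\sigma_j}\le\frac CR.\tag{3}$$

For an index set $\alpha$ with $j$ elements, write $\sigma_\alpha=\prod_{i\in\alpha}\sigma_i$. Then
$$\sigma_\alpha\le(\sigma_{j+1}/\sigma_j)\,\sigma_1\cdots\sigma_j\quad\text{unless }\alpha=\{1,\dots,j\}.\tag{4}$$
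Write $[\,\cdot\,]_{\alpha\beta}$ for minors, and let $\tau=1/(8N^2)$. At least one $w_j$ is at least $\tau$.

*Case 1: exactly one index $k$ has $w_k\ge\tau$.* Let $F(Y)=\Psi(A(I+Y))/\Psi(A)$. Since
$$|\wedge^j(A(I+Y))|^2=\sum_{\alpha,\beta}\sigma_\alpha^2\,[I+Y]_{\alpha\beta}^2,$$
the second derivatives of $F$ are bounded on a fixed neighbourhood of $0$, uniformly in $A$. Differentiating and using (3) and (4), we get $DF(0)Y=\operatorname{tr}(GY)$, where $G$ is diagonal and
$$2G_{ii}=\sum_jw_j\big(\mathbf 1_{i\le j}-j/N\big)+O(1/R).$$
This differs from $\mathbf 1_{i\le k}-k/N$ by at most $2N\tau+O(1/R)$. Hence $|G_{ii}|\ge1/(4N)$ for all $i$.

Take $M=-hAG^{-1}$ with $h=h(N)$ small. Since $|P|^2\le\operatorname{tr}P$,
$$F(-hG^{-1}P)\le1-h\operatorname{tr}P+Ch^2\operatorname{tr}P.$$
This gives (P).

*Case 2: $w_k,w_l\ge\tau$ for some $k\ne l$.* For $z\in[-1,1]$, put $m_k=w_l+z$, $m_l=-w_k$, and $m_j=0$ for all other $j\in\{0,\dots,N\}$. Let $Y$ be the rank-one matrix whose $i$-th row has all entries equal to $m_i-m_{i-1}$. Put $X=A^{1/2}YA^{1/2}$.

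The leading $j\times j$ minor of $I+tY$ is $1+m_jt$. In particular $\det(A+tX)=\det A$, and
$$F(t):=\frac{\Psi(A+tX)}{\Psi(A)}=\sum_jw_j\,q_j(t)^{1/4},\qquad q_j(t)=\frac{\sum_{\alpha,\beta}\sigma_\alpha\sigma_\beta[I+tY]^2_{\alpha\beta}}{\sum_\alpha\sigma_\alpha^2}.$$
Each $q_j$ is a quadratic polynomial with bounded coefficients and $q_j(0)=1$. By (4), its coefficients differ from those of $(1+m_jt)^2$ by $O(\sigma_{j+1}/\sigma_j)$. So (3) gives
$$F'(0)=\tfrac12w_kz+O(1/R),\qquad F''(0)=-\tfrac14\sum_jw_jm_j^2+O(1/R)\le-\tau^3/8.$$
By the intermediate value theorem we can choose $z$ with $F'(0)=0$. Since $F'''$ is uniformly bounded near $0$ and $\|X\|\le C\|A\|$, the matrix $M=hX$ satisfies (L) for small $h=h(N)$. ∎

## 3. Proof of Theorem A

In both (a) and (b), $\mu$ is singular. Fix $\eta=2^{-b}\le1/4$ with $b$ an integer. For (a), require $5N^2\eta\le(N-s)/4$. For (b), take $\eta=1/4$. Constants in this section depend only on $N$, and in (a) on $s$.

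### 3.1. Good cubes

Let $Q_n(x)$ be the dyadic cube of side $2^{-n}$ containing $x$. Write $\ell(Q)$ for the side of $Q$ and $\theta(Q)=\mu(Q)/|Q|$ for its density. Since $\mu$ is singular, $\theta(Q_n(x))\to\infty$ for $\mu$-a.e. $x$.

Let $Q^\circ$ be the cube concentric with $Q$ of side $(1-2\eta)\ell(Q)$. A dyadic cube of positive measure is *good* if $\mu(Q^\circ)\ge\mu(Q)/2$, and *bad* otherwise. After translating $\mu$, we may assume that $\mu$-a.e. $x$ lies on no dyadic boundary and satisfies
$$\#\{0\le k\le n:\ Q_k(x)\text{ is bad}\}\le5N\eta\,n\quad\text{for all large }n.\tag{5}$$

To see this, consider the events $x\notin Q_k(x)^\circ$. By the ergodic theorem, they have limiting frequency at most $2N\eta$ for Lebesgue-a.e. $x$. By Fubini's theorem, after a generic translation the same holds for $\mu$-a.e. $x$. The $k$-th event is determined by $Q_{k+b}(x)$, and its conditional $\mu$-probability given $Q_k(x)$ exceeds $1/2$ when that cube is bad. The strong law for bounded martingale differences, applied in each residue class modulo $b$, gives (5).

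Fix a smooth even function $\zeta_0$ with compact support in $(-1/2,1/2)$, nonincreasing on $[0,\infty)$ and equal to $1$ on $[0,1/2-\eta]$. For a cube $Q$ with centre $x_Q$, the *cutoff of $Q$* is
$$\zeta(x)=\prod_i\zeta_0\big((x-x_Q)_i/\ell(Q)\big).$$

### 3.2. One step

Let $p$ be a sufficiently large parameter. Put
$$\varepsilon_j=2^{-j}p^{-N},\qquad H=C_0\,p^{(N-1)/(2N)},\qquad H_j=(2-2^{1-j})H,$$
where $C_0$ is fixed in the proof of Lemma 3. By (2), every matrix with $\Psi(A)\le2H$ satisfies $\|A\|^N\le K_p\det A$, where $K_p=Cp^{N-1}$. Writing $A+E=A(I+A^{-1}E)$, we also get for such $A$ that
$$\|E\|\le C\varepsilon_j\|A\|\ \Longrightarrow\ \det(A+E)>0\ \text{ and }\ \Psi(A+E)\le(1+C'2^{-j}/p)\,\Psi(A).\tag{6}$$

Write $A_Q=Df(x_Q)$. We say that a good cube $Q$ is *ready for $f$ with counter $j\ge0$* if:

- $f$ is smooth in the interior of $Q$, and $\ell(Q)|D^2f|\le\varepsilon_j\|Df\|$ there;
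- $\det A_Q>0$, with $\Psi(A_Q)<1$ if $j=0$, and $1\le\Psi(A_Q)\le H_j$ if $j\ge1$.

The first condition implies $\|Df-A_Q\|\le C\varepsilon_j\|A_Q\|$ in $Q$.

**Lemma 3.** *Let $Q$ be ready with counter $j$ for a Lipschitz map $f$. There is a Lipschitz map $\tilde f$, equal to $f$ off a compact subset of the interior of $Q$, with $\det D\tilde f>0$ and $\Psi(D\tilde f)\le2H$ a.e. in $Q$. There are also disjoint proper dyadic subcubes $Q'$ of $Q$, called its children, which cover $\mu$-almost all of $Q$. Each is ready for $\tilde f$ with counter $0$ or $j+1$. Writing $A_{Q'}=D\tilde f(x_{Q'})$, the following hold.*

*(i) If $j=0$, then $\|D\tilde f\|\le Cp\|A_Q\|$ in $Q$. The children with $\|A_{Q'}\|\le2e^{-p}\|A_Q\|$ carry at least half of $\mu(Q)$.*

*(ii) If $j\ge1$, then $\|D\tilde f\|\le2\|A_Q\|$ in $Q$, and every child has $\Psi(A_{Q'})\le(1+2^{-j})\Psi(A_Q)$. The children with $\Psi(A_{Q'})\le(1-c)\Psi(A_Q)$ carry at least a quarter of $\mu(Q)$.*

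*(iii) If $S$ is dyadic and $Q'\subset S\subset Q$, then $\theta(S)\le\varepsilon_j^{-C}2^{N\beta}\theta(Q)$, where $\beta$ is the number of bad cubes between $S$ and $Q$.*

*Proof.* Write $A=A_Q$, $\ell=\ell(Q)$ and $\varepsilon=\varepsilon_j$, and let $\zeta$ be the cutoff of $Q$. In each of three cases we construct $\tilde f$ together with disjoint dyadic *pieces* $T$ covering $\mu$-almost all of $Q$. Inside each piece, $\tilde f$ will be smooth, with
$$\ell(T)|D^2\tilde f|\le C\varepsilon^{-1}\|D\tilde f\|.\tag{7}$$

*Contraction: $j=0$.* Use coordinates centred at $x_Q$. Put $g(x)=e^{-p\zeta(x)}x$ and $\tilde f=f\circ g$. Then $g(Q)\subset Q$ and $Dg=e^{-p\zeta}B$, where $B=I-p\,x\otimes\nabla\zeta$.

Let $\kappa=1+p\ell|\nabla\zeta|\le Cp$. If $\partial_i\zeta\ne0$, then $|x_i|\ge\ell/4$ and $x_i\partial_i\zeta<0$. Therefore $\det B=1-p\,x\cdot\nabla\zeta\ge c\kappa$. Minors are affine along rank-one lines, so $|\wedge^kB|\le C\kappa$. By (2), $Df$ has bounded condition number in $Q$. Consequently
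$$\Psi(D\tilde f)\le C\kappa^{(N-1)/(2N)}\le H=H_1,$$
and this fixes $C_0$.

We also have
$$ce^{-p\zeta}\|A\|\le\|D\tilde f\|\le Cp\|A\|,\qquad \ell|D^2\tilde f|\le Cp^2e^{-p\zeta}\|A\|.$$
So (7) holds with the single piece $Q$. On $Q^\circ$ we have $\|D\tilde f\|\le2e^{-p}\|A\|$.

*Repair: $j\ge1$ and (L) holds for $A$.* Write $M=a\otimes\nu$ with $|\nu|=1$, and put
$$\tilde f=f+\varepsilon\ell\,\zeta\,a\sin\phi,\qquad\phi(x)=\frac{x\cdot\nu}{\varepsilon\ell}+\phi_0.$$
Choose $\phi_0\in\{0,\pi/2\}$ so that $\cos^2\phi\ge1/2$ on at least half of the mass of $Q^\circ$. Then
$$D\tilde f=A+(\zeta\cos\phi)M+O(\varepsilon\|A\|),$$
and (7) holds with the single piece $Q$.

*Repair: $j\ge1$ and (P) holds for $A$.* The pieces are the maximal dyadic cubes $T\subset Q$ with $\theta(T)>\varepsilon^{-N}\theta(Q)$. They cover $\mu$-almost all of $Q$, and their total volume is at most $\varepsilon^N|Q|$. Let $U$ be the union of the interiors of the cubes $3T$. Lemma 1, rescaled to a ball containing $3Q$, gives a Lipschitz field $v=\nabla\varphi$ with
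$$0\le Dv\le I,\qquad\operatorname{tr}Dv\ge1\text{ a.e. in }U,\qquad|v|\le C\varepsilon\ell\text{ in }3Q.$$

We smooth $v$ inside $U$. Let $\varrho$ be a regularized distance to the complement of $U$ [St, Ch. VI, §2]. It is $C$-Lipschitz, comparable to $\operatorname{dist}(\cdot,U^c)$, and smooth in $U$ with $|D^2\varrho|\le C/\varrho$. With a standard mollifier $\chi$, put
$$\tilde v(x)=\int v(x+\varepsilon\varrho(x)z)\chi(z)\,dz,\qquad\tilde f=f+\zeta M\tilde v.$$
The field $\tilde v$ is Lipschitz, and it is smooth in $U$. There
$$D\tilde v=P+O(\varepsilon),\qquad P(x)=\int Dv(x+\varepsilon\varrho(x)z)\chi(z)\,dz,$$
so $0\le P\le I$ and $\operatorname{tr}P\ge1$ at every point of $U$. Differentiating the kernel gives $|D^2\tilde v|\le C/(\varepsilon\varrho)$.

Off $U$ we have $\tilde v=v$, so $D\tilde v=Dv=:P$ a.e. there. Thus
$$D\tilde f=A+M(\zeta P)+O(\varepsilon\|A\|)$$
a.e. in $Q$, and at every interior point of a piece. Since $\varrho\ge c\,\ell(T)$ on $T$, (7) holds.

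In both repair cases, Lemma 2 and (6) give
$$\Psi(D\tilde f)\le(1+C2^{-j}/p)\Psi(A)\le H_{j+1}.$$
They also give $\Psi(D\tilde f)\le(1-c)\Psi(A)$ on a subset of $Q^\circ$ of measure at least $\mu(Q)/4$.

*The children.* Divide each piece $T$ into equal dyadic cubes with side in $(\varepsilon^3\ell(T)/2,\ \varepsilon^3\ell(T)]$. The children are the maximal good cubes contained in these. By (5) they cover $\mu$-almost all of $Q$.

By (7), on each child
$$\ell(Q')|D^2\tilde f|\le C\varepsilon^2\|D\tilde f\|\le\varepsilon_{j+1}\|D\tilde f\|.$$
Give $Q'$ counter $0$ if $\Psi(A_{Q'})<1$, and counter $j+1$ otherwise. It is then ready.

Each child lies in $Q^\circ$ or is disjoint from it, which gives (i). Applying (6) within each child, and decreasing $c$, gives (ii).

For (iii), note that passing to a dyadic subcube of half the side multiplies $\theta$ by at most $2^N$. Down to the level of the pieces we have $\theta\le2^N\varepsilon^{-N}\theta(Q)$. The subdivision costs a factor of at most $(2\varepsilon^{-3})^N$. Each further halving starts from a bad cube. ∎

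### 3.3. The map

Start with the identity map. The maximal good dyadic cubes of side at most $1$ are ready with counter $0$, and they cover $\mu$-almost everything. Call them *roots*. Apply Lemma 3 to the roots, then to their children, and so on. Call all these cubes *active*.

The modification in an active cube depends only on those made in its ancestors. List the active cubes with parents before children, and perform the modifications one at a time.

Each resulting map $f_i$ is Lipschitz, satisfies $\|Df_i\|^N\le K_p\det Df_i$, and is the identity outside a compact set. By Reshetnyak's theorem [Ri] it is open, discrete and sense-preserving. Having degree one, it is a homeomorphism. All the $f_i$ fix $\mathbb Z^N$ pointwise. So a subsequence converges locally uniformly to a $K_p$-quasiconformal map $f$ [V1, §§21, 37].

### 3.4. Behaviour at a typical point

Choose $x$ at random according to normalized $\mu$ on a root, and follow the chain of active cubes containing $x$. Split the chain into *cycles*, starting a new cycle at each cube with counter $0$. Let $\tau_i$ be the number of steps in the $i$-th cycle.

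After the contraction that opens a cycle, $\Psi\le H$. By (ii), each repair multiplies $\Psi$ by at most $1-c$ with conditional probability at least $1/4$. All the other repairs in the cycle together multiply it by at most $\prod_j(1+2^{-j})<e$. The cycle ends as soon as $\Psi<1$.

So, conditionally on the past, $\tau_i$ is stochastically dominated by a sum of $C\log p$ independent geometric variables of mean $4$. In particular $\mathbb E(\tau_i^4\mid\text{past})\le C\log^4p$.

We now use (i) and the strong law for martingale differences bounded in $L^2$. Almost surely, for all large $m$,
$$\sum_{i\le m}\tau_i\le Cm\log p,\qquad\sum_{i\le m}\tau_i^2\le Cm\log^2p,$$
and at least $m/3$ of the first $m-1$ contractions multiply $\|A_Q\|$ by at most $2e^{-p}$.

For large $n$, let $Q$ be the smallest active cube strictly containing $Q_n(x)$. Suppose it belongs to cycle number $m=m(n,x)$. Then $m\to\infty$ as $n\to\infty$.

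Every modification after the one in $Q$ takes place in a cube that is contained in $Q_n(x)$ or disjoint from it. These modifications do not change the image of $Q_n(x)$. So (i) and (ii) give, for large $n$,
$$\operatorname{diam}f(Q_n(x))\le C2^{-n}e^{-pm/3}\prod_{i\le m}\big(Cp\,2^{\tau_i}\big)\le2^{-n}e^{-pm/4}.\tag{8}$$

Since $f$ is quasisymmetric, $\operatorname{diam}f(B(x,2^{-n}))$ is at most a constant multiple of the left side of (8). Hence $Df(x)=0$. This proves (b).

For (a), we show that the density cannot grow much without many cycles taking place. Within cycle $i$,
$$\sum_{j<\tau_i}\log(1/\varepsilon_j)\le C(\tau_i\log p+\tau_i^2).$$
So (iii) and (5) give, for large $n$,
$$\log_2\theta(Q_n(x))\le Cm\log^2p+5N^2\eta\,n.\tag{9}$$

Let $\dim\mu<t\le(N+s)/2$. By the mass distribution principle, $\mu$-a.e. $x$ satisfies $\mu(Q_n(x))\ge2^{-nt}$ for infinitely many $n$. For such $n$, the left side of (9) is at least $(N-s)n/2$. By the choice of $\eta$, this forces $m\ge cn/\log^2p$.

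Put $\gamma=cp/\log^2p$. By (8), almost every $x$ lies in infinitely many dyadic cubes $S$ with
$$\mu(S)\ge\ell(S)^t\qquad\text{and}\qquad\operatorname{diam}f(S)\le\ell(S)^\gamma.$$
A given root contains $O(2^{nt})$ such cubes of side $2^{-n}$. So the sum of $(\operatorname{diam}f(S))^\alpha$ over these cubes converges whenever $\alpha>t/\gamma$. Hence $\dim f_*\mu\le t/\gamma$.

Neither $f$ nor $\gamma$ depends on $t$, so we may let $t\downarrow\dim\mu$. For large $K$, choosing $p$ with $K_p=K$ proves (a). For the remaining bounded range of $K$, use the identity map and enlarge $C(N,s)$.

For (c), the estimate used in (8) shows that $\|A_Q\|$ is bounded along almost every chain. Fix a large $\Lambda$, and make no modification in or below any active cube with $\|A_Q\|>\Lambda$. The resulting map is $K_p$-quasiconformal and $Cp\Lambda$-Lipschitz. Estimates (8) and (9) still hold at almost every point whose chain is never stopped. Since $\mu$ is finite, the measure of the stopped points tends to $0$ as $\Lambda\to\infty$. ∎

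## 4. Proof of Theorem B

Write $d(x,y)$ for $d(f(x),f(y))$. We choose a large $L=L(n)$, then a large $\Lambda=\Lambda(n,L)$, and finally a small $\varepsilon$. Constants $c,C$ depend only on $n$, and $C_L$ depends on $n$ and $L$. The symbol $o(1)$ denotes a quantity that tends to $0$ as $\varepsilon\to0$ with $n,L,\Lambda$ fixed, uniformly in the map, the location and the scale.

By (1), the factors $\lambda(B)$ of two nearby balls of comparable size have ratio $1+O(\varepsilon)$. Iterating this shows that $d$ is continuous. It also shows that, for fixed $r$, the quantities $\lambda(B(x,r))^{\pm1}$ grow at most polynomially in $x$. So all the weighted integrals below are finite.

### 4.1. Averaged stretch factors

Fix a unit vector $e$. Fix also a smooth radial probability density $\chi$, supported in $B(0,2)$ and positive on $\overline B(0,1)$. We use the following independent random variables:

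- $\xi,\xi_1,\xi_2,\dots$, with density $\chi$;
- $s,t$, uniform on $\{0,1\}$;
- $S,T$, uniform on $[0,1]$.

Put $Y=\sum_{j\ge1}2^{-j}\xi_j$. Then $(\xi+Y)/2$, $(s+S)/2$ and $(t+T)/2$ have the laws of $Y$, $S$ and $T$.

For $k\ge0$, $r_k=2^{-k}$ and $v\ne0$, let
$$F_k(x,v)=\frac{d(x,x+r_kv)}{r_k|v|},\qquad\delta_k(x,v)=\mathbb EF_{k+1}(x+r_{k+1}tv,v)-F_k(x,v).$$
The triangle inequality gives $\delta_k\ge0$. Define
$$\rho_k(x)=\mathbb EF_k(x+r_kY,e),$$
$$a_k(x,v)=\mathbb EF_k(x+r_k(Y+Se),v),\qquad b_k(x,v)=\mathbb E\rho_k(x+r_kTv),\qquad c_k=a_k-b_k.$$
Thus $c_k$ measures how far an averaged distance is from the line integral of $\rho_k$.

Put $Z=\xi+se$ and $Z^v=\xi+se+tv$. The identities in law above give
$$\begin{aligned}
\mathbb E\rho_{k+1}(x+r_{k+1}Z)&=\rho_k(x)+\beta_k(x),&\beta_k(x)&=\mathbb E\delta_k(x+r_kY,e),\\
\mathbb Ea_{k+1}(x+r_{k+1}Z^v,v)&=a_k(x,v)+\alpha_k(x,v),&\alpha_k(x,v)&=\mathbb E\delta_k(x+r_k(Y+Se),v),\\
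\mathbb Eb_{k+1}(x+r_{k+1}Z^v,v)&=b_k(x,v)+\bar\beta_k(x,v),&\bar\beta_k(x,v)&=\mathbb E\beta_k(x+r_kTv).
\end{aligned}\tag{10}$$

Let $\mathcal A=\{v:L-2\le|v|\le L+2\}$, and write $\mathbb E_v$ for the uniform average over $\mathcal A$. Let $\Theta$ be the probability density proportional to $e^{-\varepsilon|x|}$. For $y,z\in B(x,20Lr_k)$ we have
$$d(y,z)=\rho_k(x)\big(|y-z|+o(1)r_k\big),\qquad\Theta(y)=(1+o(1))\Theta(x).\tag{11}$$

Consequently, for $v\in\mathcal A$, the values of $\rho,a,b$ at levels $k$ and $k\pm1$, at points within $10Lr_k$ of $x$, all equal $(1+o(1))\rho_k(x)$. So translating by at most $10Lr_k$, or changing $k$ by one, changes the weights $\rho_k^{-j}\Theta$ ($j=1,2,3$) by a factor $1+o(1)$. We use this freely.

Define a weighted norm and an oscillation by
$$\|g\|_k^2=\int|g|^2\rho_k^{-3}\Theta\,dx,\qquad\mathcal O_k(g)=\sup_{|y|\le r_k}\|g(\cdot+y)-g\|_k^2.$$
Splitting a translation into short steps gives
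$$\|g(\cdot+y)-g\|_k^2\le C(1+|y|/r_k)^2\,\mathcal O_k(g)\qquad(|y|\le10Lr_k).\tag{12}$$
In the other direction,
$$\mathcal O_k(g)\le C\int\operatorname{Var}\big[g(x+r_k\xi)\big]\,\rho_k^{-3}\Theta\,dx.\tag{13}$$
To prove (13), write $y=z+(y-z)$ and average over $z\in B(0,r_k)\cap B(y,r_k)$. Then use that $\xi_1-\xi_2$ has density bounded below on the unit ball.

The quantities to be compared are
$$W_k=\int\rho_k^{-1}\Theta,\qquad D_k(v)=\int\delta_k(\cdot,v)\rho_k^{-2}\Theta,\qquad V_k=\mathcal O_k(\rho_k),\qquad A_k=\mathbb E_v\mathcal O_k(c_k(\cdot,v)).$$
Fix $m\ge1$ and put
$$D=\sum_{k=0}^{m-1}D_k(e),\qquad D'=\sum_{k=0}^{m-1}\mathbb E_vD_k(v),\qquad V=\sum_{k=0}^mV_k,\qquad A=\sum_{k=1}^mA_k.$$
We prove three inequalities:
$$W_m+D\le C(W_0+V),\tag{I}$$
$$D'+\Lambda A\le CD+\frac{C_L}{\Lambda}V+o(1)(W_0+W_m),\tag{II}$$
$$LV\le CD'+C_LA+o(1)(V+D+W_m).\tag{III}$$
Only (III) uses $n\ge2$. Its factor $L$ will close the estimate.

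### 4.2. Proof of (I)

Expand $1/u$ about the mean in the first line of (10). This gives
$$\mathbb E\frac1{\rho_{k+1}(x+r_{k+1}Z)}\le\frac1{\rho_k(x)}-\frac{\beta_k(x)}{2\rho_k(x)^2}+E_k(x),\tag{14}$$
where $E_k(x)=C\rho_k(x)^{-3}\operatorname{Var}[\rho_{k+1}(x+r_{k+1}Z)]$. By (12), $\int E_k\Theta\le CV_{k+1}$.

Let $X_0$ have density $\Theta$, and let $X_{k+1}=X_k+r_{k+1}Z_k$, where the $Z_k$ are independent copies of $Z$. The total displacement is bounded, so each $X_k$ has density $(1+o(1))\Theta$. Evaluate (14) at $X_k$, take expectations, and sum over $k<m$. The terms $\mathbb E[1/\rho_k(X_k)]$ telescope, and (I) follows.

### 4.3. Proof of (II)

Fix $v\in\mathcal A$ and let
$$\mathcal B(c,b)=-\frac c{b^2}-\Lambda\frac{c^2}{b^3}.$$
Write $\rho=\rho_k(x)$. All relevant values of $(c,b)$ lie in a rectangle $|c|,|b-\rho|\le o(1)\rho$. There we have $|\mathcal B|\le o(1)/\rho$ and
$$\rho^2\mathcal B_c=-1+o(1),\qquad\rho^2\mathcal B_b=o(1),$$
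$$\rho^3\mathcal B_{cc}=-2\Lambda+o(1),\qquad\rho^3\mathcal B_{cb}=2+o(1),\qquad\rho^3\mathcal B_{bb}=o(1).$$

Let $(c',b')$ be the value of $(c_{k+1},b_{k+1})$ at $(x+r_{k+1}Z^v,v)$. By (10), its mean is $(c_k+\alpha_k-\bar\beta_k,\ b_k+\bar\beta_k)$. Expand about this mean, and use Young's inequality on the mixed term. We obtain
$$\mathbb E\mathcal B(c',b')\le\mathcal B(c_k,b_k)-\frac{\alpha_k}{2\rho^2}+\frac{2\bar\beta_k}{\rho^2}-\frac{\Lambda\operatorname{Var}c'}{2\rho^3}+\frac{C\operatorname{Var}b'}{\Lambda\rho^3}.$$

Conditioning on $s,t$ and using (13) gives
$$\int\operatorname{Var}c'\;\rho_k^{-3}\Theta\ge C^{-1}\mathcal O_{k+1}(c_{k+1}(\cdot,v)).$$
Since $b_{k+1}$ is an average of translates of $\rho_{k+1}$, (12) gives
$$\int\operatorname{Var}b'\;\rho_k^{-3}\Theta\le C_LV_{k+1}.$$
Now telescope as in §4.2, using the chain with steps $Z^v$, and average over $v$. This proves (II).

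### 4.4. An estimate for transverse derivatives

In this subsection and the next, fix $k\ge1$ and rescale so that $r_k=1$. We drop the index $k$ from $\rho$, $c$, $\|\cdot\|$ and $\mathcal O$.

Let $\Pi_v$ be the orthogonal projection onto $v^\perp$. For a unit vector $\theta$, put
$$\mathcal T_\theta g(x)=\int\chi(v-L\theta)\,|v|\int_{-1}^1(1-|u|)\,\Pi_v\nabla g(x+uv)\,du\,dv.$$
Write $\mathbb E_\theta$ for the average over the unit sphere.

**Lemma 4.** *For $g=\chi*\rho$,*
$$L\,\mathcal O(g)\le C\,\mathbb E_\theta\|\mathcal T_\theta g\|^2+o(1)\,\mathcal O(\rho).$$

*Proof.* The Fourier multiplier of $\mathcal T_\theta$ is $im_\theta$, where
$$m_\theta(\zeta)=\int\chi(v-L\theta)\,|v|\left(\frac{\sin(\zeta\cdot v/2)}{\zeta\cdot v/2}\right)^2\Pi_v\zeta\,dv.$$
Let $\omega=\zeta/|\zeta|$. The integrand of $\omega\cdot m_\theta$ is nonnegative.

Since $n\ge2$, the directions with $|\theta\cdot\omega|\le1/(2L)$ have probability at least $1/(CL)$. For such $\theta$, the set
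$$\{v\in B(L\theta,1):\ |v\cdot\omega|\le\min(1,1/|\zeta|)\}$$
has volume at least $C^{-1}\min(1,1/|\zeta|)$. On this set the integrand of $\omega\cdot m_\theta$ is at least $L|\zeta|/C$. Hence $|m_\theta(\zeta)|\ge C^{-1}L\min(|\zeta|,1)$ for these $\theta$, and
$$\mathbb E_\theta|m_\theta(\zeta)|^2\ge C^{-1}L\min(|\zeta|^2,1).$$
By Plancherel's theorem, for $w\in L^2$ and $|y|\le1$,
$$L\,\|(\chi*w)(\cdot+y)-\chi*w\|_{L^2}^2\le C\,\mathbb E_\theta\|\mathcal T_\theta(\chi*w)\|_{L^2}^2.$$

Both operators applied to $w$ here are convolutions, with kernels supported in $B(0,2L)$ and of $L^1$-norm at most $C_L$. The weight $(\rho^{-3}\Theta)^{1/2}$ varies by a factor $1+o(1)$ over distances $2L$. Applying the last inequality to $(\rho^{-3}\Theta)^{1/2}w$ therefore gives
$$L\,\mathcal O(\chi*w)\le C\,\mathbb E_\theta\|\mathcal T_\theta(\chi*w)\|^2+o(1)\|w\|^2.\tag{15}$$

To control the last term, we treat low frequencies separately. By the divergence theorem, the mean of the tangential gradient of $g$ over a sphere is $(n-1)/n$ times the mean of $\nabla g$ over the enclosed ball. Since $\mathbb E_\theta\chi(v-L\theta)$ is radial in $v$, it follows that
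$$\mathbb E_\theta\mathcal T_\theta g=\kappa\,\nabla(\psi*g),$$
where $\kappa\ge L/4$ and $\psi$ is a probability measure on $B(0,L+2)$. Therefore
$$\mathcal O(\psi*g)\le2\|\nabla(\psi*g)\|^2\le CL^{-2}\,\mathbb E_\theta\|\mathcal T_\theta g\|^2.\tag{16}$$

Apply (15) to $w=\rho-\psi*\rho$. We have $\|w\|^2\le C_L\mathcal O(\rho)$ by (12). Also $\chi*w=g-\psi*g$, and $\|\mathcal T_\theta(g-\psi*g)\|\le3\|\mathcal T_\theta g\|$. Adding (16) proves the lemma. ∎

### 4.5. Proof of (III)

Let $U=\xi+Y+Se$ and $\hat d(y,z)=\mathbb E\,d(y+U,z+U)$. This function satisfies the triangle inequality. By the definitions of $a_k$ and $b_k$,
$$\hat d(x,x+v)=|v|\int_0^1g(x+uv)\,du+H(x,v),\tag{17}$$
where $g=\chi*\rho$ and $H(\cdot,v)=|v|\,\chi*c(\cdot,v)$.

We test the triangle inequality on long segments bent at the midpoint. For fixed $x$ and $\theta$, and for $|h|\le1$, put
$$G(h)=\int\chi(v-L\theta)\big[\hat d(x-v,x+h)+\hat d(x+h,x+v)-\hat d(x-v,x+v)\big]dv\ \ge0.$$

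*An upper bound for $\nabla G(0)$.* Use (11) to write $d(y,z)=\rho(x)|y-z|+\mathrm{err}(y,z)$, with $|\mathrm{err}|\le o(1)\rho(x)$. The Euclidean part contributes
$$\rho(x)\int\chi(v-L\theta)\big(|v+h|+|v-h|-2|v|\big)dv$$
to $G$. This has gradient zero at $h=0$, and Hessian of norm at most $C\rho(x)/L$.

In the first two error terms, change variables from $(v,\xi)$ to the two arguments of $\mathrm{err}$. Then $h$ appears only in the smooth kernel $\chi(v-L\theta)\chi(\xi)$. So the error contributes a function of $h$ with $C^2$-norm $o(1)\rho(x)$.

Thus $|\nabla G(0)|\le o(1)\rho(x)$, and $\|D^2G\|\le\Gamma:=C\rho(x)/L$. The point $h=-\nabla G(0)/\Gamma$ lies in the unit ball. Taylor's formula and $G(h)\ge0$ give
$$|\nabla G(0)|^2\le2\Gamma\,G(0).$$
Moreover,
$$G(0)=\int\chi(v-L\theta)\,2|v|\;\mathbb E\delta_{k-1}(x-v+U,v)\,dv.$$
The function $\mathbb E_\theta(\chi+|\nabla\chi|)(v-L\theta)$ is at most $C\mathbf 1_{\mathcal A}(v)/|\mathcal A|$. Regarding $\nabla G(0)$ as a function of $x$, we conclude that
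$$\mathbb E_\theta\|\nabla G(0)\|^2\le C\,\mathbb E_vD_{k-1}(v).\tag{18}$$
The constant here does not depend on $L$.

*A formula for $\nabla G(0)$.* Insert (17) into $G$. For fixed $v$, the sum of the two line integrals does not change when $h$ moves along $v$. For $h\perp v$, its derivative at $0$ in the direction $h$ is
$$|v|\int_{-1}^1(1-|u|)\,h\cdot\nabla g(x+uv)\,du.$$
So the line integrals contribute $\mathcal T_\theta g(x)$ to $\nabla G(0)$.

The remaining terms that depend on $h$ are $H(x-v,v+h)$ and $H(x+h,v-h)$. Substitute $v\mapsto v-h$ in the first and $v\mapsto v+h$ in the second, and then differentiate. This gives $\nabla G(0)=\mathcal T_\theta g+R_\theta$, where
$$\begin{aligned}R_\theta(x)={}&\int\chi(v-L\theta)\big[\nabla_xH(x-v,v)+\nabla_xH(x,v)\big]dv\\&+\int\nabla\chi(v-L\theta)\big[H(x,v)-H(x-v,v)\big]dv.\end{aligned}$$
Since $\nabla_xH=|v|\,\nabla\chi*c$ and $\int\nabla\chi=0$, estimate (12) gives $\mathbb E_\theta\|R_\theta\|^2\le C_LA_k$.

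Combining this with (18) and Lemma 4, we get
$$L\,\mathcal O(g)\le C\,\mathbb E_vD_{k-1}(v)+C_LA_k+o(1)V_k.\tag{19}$$

The first line of (10) reads $\rho_{k-1}=\mathbb E\,g(\cdot+se)-\beta_{k-1}$. Since $0\le\beta_{k-1}\le o(1)\rho$,
$$V_{k-1}\le C\,\mathcal O(g)+C\|\beta_{k-1}\|^2\le C\,\mathcal O(g)+o(1)D_{k-1}(e).$$
Insert (19) and sum over $1\le k\le m$. The one remaining term satisfies $V_m\le o(1)W_m$ by (11). This proves (III).

### 4.6. Conclusion

Take $\Lambda$ larger than the constants $C_L$ in (II) and (III), and then take $\varepsilon$ small. Applying (III), (II) and (I) in turn gives
$$LV\le C_*(W_0+V),$$
where $C_*$ depends only on $n$. Choosing $L\ge2C_*$ at the outset, we get $V\le W_0$ for every $m$. Hence $\sum_kV_k<\infty$.

Return to the chain $X_k$ of §4.2. We now know that $\sum_k\mathbb E\,E_k(X_k)<\infty$. By (14),
$$\frac1{\rho_k(X_k)}+\mathbb E\Big[\sum_{j\ge k}E_j(X_j)\ \Big|\ X_0,\dots,X_k\Big]$$
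is a nonnegative supermartingale, so it is almost surely bounded.

The limit $X_\infty=\lim X_k$ has an everywhere positive density, and $|X_\infty-X_k|\le Cr_k$. Therefore $\inf_k\rho_k(x)>0$ for Lebesgue-a.e. $x$. By (11), $d(x,y)\ge\frac12\rho_k(x)|x-y|$ when $r_{k+1}\le|x-y|\le r_k$. This proves the first assertion of Theorem B.

It follows that almost all of $\mathbb R^n$ is covered by countably many sets on each of which $f$ has a Lipschitz inverse. So $\mathcal H^n(f(E))=0$ implies $|E|=0$. ∎

## 5. Proof of Corollary C

For (b), apply Theorem A(a) to $\mathcal H^n$ restricted to $\mathbb R^n\times\{0\}$, and Theorem A(c) to $\mathcal H^n$ restricted to $[0,1]^n\times\{0\}$.

For (a), we first claim that for each $\varepsilon>0$ there is $K_0>1$ such that every $K_0$-quasiconformal map of $\mathbb R^N$ is an $\varepsilon$-almost similarity. If not, normalizing by similarities gives maps that fix $0$ and $e_1$, have dilatation tending to $1$, and violate (1) on the unit ball. A subsequence converges locally uniformly to a $1$-quasiconformal homeomorphism of $\mathbb R^N$. By Liouville's theorem this limit is a similarity, which is a contradiction.

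Now let $E$ be $n$-rectifiable with $\mathcal H^n(E)>0$. A subset of $E$ of positive measure lies on a $C^1$ submanifold. So a smaller subset, still of positive measure, lies on the graph of an $\varepsilon$-Lipschitz function over an $n$-plane. Let $\Phi:\mathbb R^n\to\mathbb R^N$ be the parametrization of this graph. Then
$$|y-z|\le|\Phi(y)-\Phi(z)|\le(1+\varepsilon)|y-z|.$$
Thus $f\circ\Phi$ is a $C\varepsilon$-almost similarity, and $|\Phi^{-1}(E)|>0$. For small $\varepsilon$, Theorem B gives $\mathcal H^n(f(E))>0$. ∎
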